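\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\bt}{\boxtimes}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\gN}{\mathfrak N}
\newcommand{\gM}{\mathfrak M}
\newcommand{\m}[1]{\langle #1\rangle}

\begin{document}

\title[Invariant weights on quantum groupoids]
{Construction of a measured quantum groupoid from a manageable pseudo-multiplicative unitary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Measured quantum groupoid, Pseudo-multiplicative unitary, Manageability, Hopf bimodule, Haar weight, Operator-valued weight}

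\begin{abstract}
The operator algebraic definitions of a quantum groupoid take the invariant weights as an axiom. We determine when these weights can be constructed from a manageable pseudo-multiplicative unitary, over an arbitrary base von Neumann algebra $N$ with separable predual. There is exactly one obstruction, a one-parameter automorphism group of the stabilized base. It disappears if $N$ is abelian, atomic or properly infinite, and in the last two cases we obtain a measured quantum groupoid in the sense of Lesieur and Enock. In particular, every manageable pseudo-multiplicative unitary gives a measured quantum groupoid after stabilization. Without stabilization the invariant weights can fail to exist, already over a finite type~I base.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Lesieur and Enock developed a von Neumann algebraic theory of {\em measured quantum groupoids\/} \cite{Les}, \cite{En}, and Kahng and Van Daele a $C^*$-algebraic theory of {\em quantum groupoids of separable type\/} \cite{KVD}. In both, a quantum groupoid consists of an algebra $M$, a base algebra $N$ with range and source maps $\alpha,\beta$, a comultiplication $\Delta$, and a left and a right invariant weight. The case $N=\mathbb C$ is that of locally compact quantum groups \cite{KV}. The weights are postulated, and the rest of the theory, beginning with the fundamental operator $W$, is derived from them. Kahng's passage \cite{K} from weak multiplier Hopf algebras to $C^*$-algebras proceeds in the same order: its input includes positive integrals and a quasi-invariance condition.

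For classical measure groupoids, the existence of a Haar system is a theorem of Hahn \cite{Hahn}. The natural input for a quantum version is the operator $W$ itself. For $N=\mathbb C$ this is a multiplicative unitary \cite{BS}, and Woronowicz showed that his {\em manageability\/} condition yields an antipode with a polar decomposition \cite{Wor}. Over a general base it is a pseudo-multiplicative unitary \cite{EV}, and the one attached to a measured quantum groupoid is again manageable \cite{Les}. Kahng \cite{Kmpi} extended Woronowicz's results to multiplicative partial isometries. None of these constructions produces invariant weights. Woronowicz \cite{Wor2} and Van Daele \cite{VD} observed that a suitably weighted trace restricts to an invariant weight, but they could verify its semifiniteness only in examples. See \cite[\S5.5]{VDsurvey} for a discussion of the problem.

The purpose of this paper is to solve the existence problem over an arbitrary base. Let $W$ be a manageable pseudo-multiplicative unitary over $N$. We prove the following (Theorem~\ref{main}).
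\begin{itemize}
\item The amplified algebra $\cB(\ell^2)\otimes M$ always has a left invariant operator-valued weight. Its modular group restricts to a one-parameter group $\gamma$ on $\cB(\ell^2)\otimes\beta(N)$, unique up to cocycle perturbation.
\item The algebra $M$ itself has invariant operator-valued weights if and only if a perturbation of $\gamma$ fixes the projection $e_{11}\otimes1$.
\item This holds if $N$ is abelian, atomic or properly infinite. In the last two cases we obtain a measured quantum groupoid.
\item It fails for some $W$ over $L^\infty(\mathbb R_-)\oplus\bigl(M_2\otimes L^\infty(\mathbb R_+)\bigr)$.
\end{itemize}
So the quantum version of Hahn's theorem is true stably, and false as it stands. The obstruction is invisible for quantum groups and for classical groupoids. It is also absent when the base is a direct sum of matrix algebras, the typical situation in \cite{K}. We work with von Neumann algebras throughout, and do not treat the $C^*$-algebraic refinement or the axioms of \cite{Kmpi}.

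We take the invariance of a weighted trace from \cite{Wor2}, \cite{VD}. To make it semifinite, we use the tensor product of the regular corepresentation with its conjugate. This is a multiple of either factor, so a density can be chosen freely on a multiplicity space. When invariant weights are known to exist, the result is essentially the bidual weight studied by Vaes \cite{Va}.

Here is the plan. Section~\ref{sec1} collects the tools on bimodules, and Section~\ref{sec2} describes the Hopf bimodule of $W$. In Section~\ref{sec3} we define manageability and obtain the unitary antipode. In Section~\ref{sec4} we construct and classify the left invariant weights on $\cB(\ell^2)\otimes M$. Section~\ref{sec5} contains the quasi-invariance property, the counterexample and the main theorem. Two general facts on von Neumann algebras are proved in the Appendix (Section~\ref{appx}).

\section{The framework: Bimodules and operator-valued weights}\label{sec1}

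\subsection{Preliminaries}

Hilbert spaces are separable, von Neumann algebras have separable preduals, and n.s.f.\ means normal, semifinite and faithful. Our reference for modular theory is \cite{Tak}. We use two elementary facts without comment. An element of the extended positive part which agrees with a bounded operator on a dense subspace is equal to it. If $\nabla$ is positive and nonsingular, a dense subspace of $\mathcal D(\nabla^z)$ that is invariant under all $\nabla^{it}$ is a core for $\nabla^z$.

Let $P\subseteq P_1$ have n.s.f.\ weights $\varphi$ and $\psi$. We need the following results of Haagerup \cite{Ha} (see also \cite[VIII.3 and IX.4]{Tak}).
\begin{itemize}
\item[(H1)] There is an n.s.f.\ operator-valued weight $T:P_1\to P$ with $\psi=\varphi\circ T$ if and only if $\sigma^\psi_t$ extends $\sigma^\varphi_t$ for all $t$. It is unique, and $[D(\varphi'\circ T):D(\varphi\circ T)]_t=[D\varphi':D\varphi]_t$ for every n.s.f.\ weight $\varphi'$.
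\item[(H2)] We have $b=\sigma^\varphi_{-i}(a)$ if and only if $\varphi(a\,\cdot\,a^*)$ and $\varphi(b^*\,\cdot\,b)$ are dominated by a multiple of $\varphi$, and $\varphi(ay)=\varphi(yb)$ for $y\in\gM_\varphi$. If $\sigma^\psi_{-i}$ extends $\sigma^\varphi_{-i}$, then $\sigma^\psi_t$ extends $\sigma^\varphi_t$ for all real $t$.
\end{itemize}

\subsection{Bimodules and flows}

Fix a von Neumann algebra $N$ with an n.s.f.\ weight $\nu$, modular group $\sigma$, and GNS data $L^2(N),\Lambda,J$. A {\em module\/} is a Hilbert space with a faithful, normal, unital left or right action of $N$. We write $X\bt Y$ for the relative tensor product with respect to $\nu$ \cite{Sau}.

A vector $\xi$ in a right module $X$ is {\em right bounded\/} if $J\Lambda(n^*)\mapsto\xi n$ extends to a bounded operator $L_\xi$. We also write $L_\xi$ for $Y\ni\eta\mapsto\xi\otimes\eta\in X\bt Y$. Symmetrically, a {\em left bounded\/} $\eta\in Y$ gives $R_\eta:\Lambda(n)\mapsto n\eta$ and $R_\eta:\xi\mapsto\xi\otimes\eta$. In a bimodule, {\em bounded\/} means both. Let $\cL(X)$ be the commutant of the right action. Every $c\in\cL(X)_+$ is a sum $\sum_iL_{\xi_i}L_{\xi_i}^*$, and $\nu(L_\xi^*cL_\xi)=\m{c\xi,\xi}$.

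The conjugate of a bimodule has the actions $n\bar\xi n'=\overline{n'^*\xi n^*}$, and $\overline{X\bt Y}=\bar Y\bt\bar X$. For an operator $t$ we put $\bar t\,\bar\xi=\overline{t\xi}$.

\begin{defn}
A {\em flow\/} on a Hilbert space $X$ with one or more actions of $N$ is a positive nonsingular operator $\nabla=\nabla_X$ such that $\Ad\nabla^{it}$ induces $\sigma_t$ on each of the actions.
\end{defn}

Relative tensor products and conjugates inherit flows, given by $\xi\otimes\eta\mapsto\nabla^{it}\xi\otimes\nabla^{it}\eta$ and $\bar\xi\mapsto\overline{\nabla^{it}\xi}$. By Connes' spatial theory \cite{Co}, the formula $\nabla=d\nu_X/d\nu^{\rm op}$ is a bijection between the flows on a right module $X$ and the n.s.f.\ weights $\nu_X$ on $\cL(X)$. For right bounded $\xi$,
\begin{equation}\label{spatial}
\nu_X(L_\xi L_\xi^*)=\|\nabla^{1/2}\xi\|^2\in[0,\infty].
\end{equation}
If $X$ is a bimodule with a flow, then (H1) gives an n.s.f.\ operator-valued weight $E_X:\cL(X)\to N$ with $\nu_X=\nu\circ E_X$.

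In that case, let $\cT_X$ be the space of entire vectors $\xi$ such that all $\nabla^z\xi$ are bounded, with $\|L_{\nabla^z\xi}\|$ and $\|R_{\nabla^z\xi}\|$ locally bounded in $z$. Put
$$
\xi^\sharp=\overline{\nabla^{1/2}\xi},\qquad \xi^\flat=\overline{\nabla^{-1/2}\xi}.
$$
These vectors lie in $\cT_{\bar X}$, and $\xi^{\sharp\sharp}=\xi^{\flat\flat}=\xi$. The next lemma is a variant of \cite[\S2.2]{En}.

\begin{lem}\label{tomita}
Let $X,Y$ be bimodules with flows.
\begin{enumerate}
\item $\cT_X$ is dense, and the operators $R_\xi$, $\xi\in\cT_X$, have no common kernel.
\item If $\xi\in\cT_X$ and $\eta\in\cT_Y$, then $\xi\otimes\eta\in\cT_{X\bt Y}$, with $(\xi\otimes\eta)^\sharp=\eta^\sharp\otimes\xi^\sharp$ and $(\xi\otimes\eta)^\flat=\eta^\flat\otimes\xi^\flat$.
\item $\nu_X(L_\xi nL_\xi^*)=\m{n\xi^\sharp,\xi^\sharp}$ for $\xi\in\cT_X$ and $n\in N_+$.
\end{enumerate}
\end{lem}

\begin{proof}
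(1). The vectors $\xi=c^*\xi_0$, with $\xi_0$ right bounded and $c\in\gN_{E_X}\cap\gN_{\nu_X}$, are total. Such a vector is right bounded and lies in $\mathcal D(\nabla^{1/2})$, and $h=E_X(L_\xi L_\xi^*)$ is bounded. For $n$ in the Tomita algebra of $\nu$, Equation~\eqref{spatial} gives
$$
\|n\nabla^{1/2}\xi\|^2=\|\nabla^{1/2}\sigma_{i/2}(n)\xi\|^2
=\nu\bigl(\sigma_{i/2}(n)h\sigma_{i/2}(n)^*\bigr)\le\|h\|\,\nu(n^*n).
$$
So $\nabla^{1/2}\xi$ is left bounded. Let $\xi'$ be a Gaussian average of $t\mapsto\nabla^{it}\xi$. Each $\nabla^z\xi'$ is an integral of $\nabla^{it}\xi$, and also of $\nabla^{it}\nabla^{1/2}\xi$, against a shifted Gaussian. As $\nabla^{it}$ preserves the norms of $L$ and $R$, we get $\xi'\in\cT_X$. This proves density.

The common kernel of the $R_\xi$ in $L^2(N)$ is $L^2(N)q$, for a $\sigma$-invariant projection $q\in N$. It contains $\Lambda(nq)$ for $n\in\gN_\nu$. So $q\cT_X=0$, and $q=0$.

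(2). The function $z\mapsto\nabla^z\xi\otimes\nabla^z\eta$ is entire, while $L_{\xi\otimes\eta}=L_\xi L_\eta$ and $R_{\xi\otimes\eta}=R_\eta R_\xi$.

(3). Both sides are bounded normal functionals of $n$, so we may take $n=kk^*$ with $k$ in the Tomita algebra. Then $L_\xi k=L_{\xi\sigma_{i/2}(k)}$, and the left side is $\|(\nabla^{1/2}\xi)k\|^2=\|k^*\xi^\sharp\|^2$.
\end{proof}

\subsection{Amplification of weights}

Let $N\subseteq P\subseteq\cB(\mathcal H)$. Let $G:P\to N$ be an n.s.f.\ operator-valued weight, and put $\Psi=\nu\circ G$. Write a right module as $X=p\bigl(\ell^2\otimes L^2(N)\bigr)$, with $p\in\cB(\ell^2)\otimes N$. The commutant of $1\bt P'$ on $X\bt\mathcal H$ is
$$
X[P]:=p\bigl(\cB(\ell^2)\otimes P\bigr)p .
$$
The restriction of $\id\otimes G$ is an n.s.f.\ operator-valued weight $X[G]:X[P]\to\cL(X)$, independent of the choice of $p$. For right bounded $\xi$,
\begin{equation}\label{ampl}
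X[G](L_\xi xL_\xi^*)=L_\xi G(x)L_\xi^*,\qquad \m{X[G](z)\xi,\xi}=\Psi(L_\xi^*zL_\xi).
\end{equation}
If $X$ has a flow, put $\Psi_X=\nu_X\circ X[G]$.

\begin{lem}\label{chain}
For every n.s.f.\ weight $\omega'$ on $P'$ we have $d\Psi_X/d\omega'=\nabla_X\bt(d\Psi/d\omega')$. In particular, $\nu_X\circ X[E_Y]=\nu_{X\bt Y}$ for a bimodule $Y$ with a flow.
\end{lem}

\begin{proof}
This is clear for $X=\ell^2\otimes L^2(N)$ and $\nu_X=\Tr\otimes\nu$. By (H1), changing $\nu_X$ by a cocycle $u_t$ multiplies the $it$-th powers of both sides by $u_t\bt1$. Finally, every right module with a flow is a flow-invariant direct summand of $\ell^2\otimes L^2(N)$, for a suitable flow.
\end{proof}

\section{The Hopf bimodule $(M,\Delta)$}\label{sec2}

\subsection{Connections}

A {\em connection\/} between bimodules $K$ and $Y$ is a bounded bimodule map $U:K\bt Y\to Y\bt K$. It is determined by either of its two families of {\em slices\/},
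$$
a_U(\eta,\eta')=L_{\eta'}^*UR_\eta\in\cB(K),\qquad b_U(\xi,\zeta)=R_\zeta^*UL_\xi\in\cB(Y).
$$
A bimodule map $t:K\to K'$ is an {\em intertwiner\/} if $(1\bt t)U=U'(t\bt1)$, that is, if it intertwines the $a$-slices. Intertwiners in the variable $Y$ are defined likewise, and they correspond to the $b$-slices.

Connections have {\em products\/} in each variable: $(U\bt1)(1\bt U')$ between $K\bt K'$ and $Y$, and $(1\bt U')(U\bt1)$ between $K$ and $Y\bt Y'$. The $b$-slices of the first and the $a$-slices of the second, at elementary tensors, are
\begin{equation}\label{products}
b_U(\xi,\zeta)\,b_{U'}(\xi_1,\zeta_1)\qquad\text{and}\qquad a_{U'}(\eta_1,\eta_1')\,a_U(\eta,\eta').
\end{equation}

They also have {\em multiples\/}. Suppose that $K$ carries a further action of $N$, by intertwiners. Let $K\m Z$ be its relative tensor product with a module $Z$ along this action. This is a direct summand of $\ell^2\otimes K$. The restriction $U^{\m Z}$ of $1\otimes U$ is a connection between $K\m Z$ and $Y$, with $a$-slices $a_U\bt1$. As $Z$ is faithful, $\ell^2\otimes K\m Z\cong\ell^2\otimes K$ compatibly with the connections. Multiples $Y\m Z$ are defined in the same way.

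\subsection{Pseudo-multiplicative unitaries}

Let $H$ carry three commuting actions of $N$: a left action $\alpha$ and right actions $\beta,\hat\beta$. We regard $H$ as a bimodule in two ways,
$$
A=(H;\alpha,\beta),\qquad B=(H;\alpha,\hat\beta).
$$
Multiples are formed along the remaining action. So, as Hilbert spaces, $A\m Z=B\bt Z$ and $B\m Z=A\bt Z$.

Let $W$ be a unitary connection between $A$ and $B$, such that $\hat\beta(N)$ acts on $A$, and $\beta(N)$ on $B$, by intertwiners. Let $U$ be a connection between some $K$ and $B$, such that $\beta(N)$ acts on $B$ by intertwiners. The {\em pentagon equation\/} for $U$ is
\begin{equation}\label{pentagon}
(1_B\bt U)(U\bt1_H)(1_K\bt W)=W^{\m K}U^{\m H}:\ K\bt A\bt B\to B\bt B\bt K .
\end{equation}
On the right we identify $B\m H\bt K$ with $A\m K\bt B$. In leg notation, this is $U_{12}U_{13}W_{23}=W_{23}U_{12}$. It can be read in two ways:
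\begin{itemize}
\item[(P1)] $W:B\m H\to B\bt B$ intertwines $U^{\m H}$ with the product of $U$ and $U$.
\item[(P2)] $U:K\bt A\to A\m K$ intertwines the product of $U$ and $W$ with $W^{\m K}$.
\end{itemize}

\begin{defn}
$W$ is a {\em pseudo-multiplicative unitary\/} over $N$ if $U=W$ satisfies \eqref{pentagon}.
\end{defn}

This is the definition of \cite{EV}, with the two factors of the target written in the opposite order. We fix such a $W$.

\subsection{The algebra $M$ and its modules}

The intertwiners $A\to A$ form a von Neumann algebra containing $\hat\beta(N)$. Let $M$ be its commutant. It is generated by $\alpha(N)$, $\beta(N)$ and the slices $a(\eta,\eta')=a_W(\eta,\eta')$.

By an {\em $M$-module\/} $K$ we mean a faithful normal representation of $M$. It is a bimodule through $\alpha$ and $\beta$. As a direct summand of $\ell^2\otimes A$, it has a unitary connection $W_K$ with $B$, whose $a$-slices are the images of the $a(\eta,\eta')$. The $M$-linear maps are exactly the intertwiners. Conversely, a bimodule with a connection which becomes isomorphic to $A$ after tensoring both with $\ell^2$ is an $M$-module in a unique way.

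Each $W_K$ satisfies the pentagon equation. By (P2), $K\bt A$ with the product connection is therefore an $M$-module, on which $x\in M$ acts as
$$
\Delta_K(x)=W_K^*(x\bt1)W_K\in K[M].
$$
Hence $K\bt K'$ is an $M$-module for all $K,K'$. This product is associative and functorial. In other words, $\Delta=\Delta_A$ is a coassociative ${}^*$-homomorphism into the fibre product $M*M=(M'\bt M')'$, with
$$
\Delta(\alpha(n))=\alpha(n)\bt1,\qquad\Delta(\beta(n))=1\bt\beta(n).
$$
This is the {\em Hopf bimodule\/} $(N,M,\alpha,\beta,\Delta)$ of $W$, as in \cite{EV}.

A {\em corepresentation\/} on a bimodule $Y$ will mean a family of isometric bimodule maps $X_K:Y\bt K\to K\bt Y$, natural in the $M$-module $K$, such that $X_{K\bt K'}=(1\bt X_{K'})(X_K\bt1)$. For example, $(W_K^*)$ is one on $B$. It absorbs all the others:

\begin{lem}\label{absorb}
For a corepresentation on $Y$, the isometry $X_A$ is a bimodule map $Y\bt B\to B\m Y$, and
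$$
W_K^{\m Y}(1_K\bt X_A)(X_K\bt1_B)=(X_A\bt1_K)(1_Y\bt W_K).
$$
\end{lem}

\begin{proof}
By naturality, $X_A$ intertwines the two actions of $M'\supseteq\hat\beta(N)$, and $X_{A\m K}=X_A\bt1_K$. The formula is naturality for the $M$-linear map $W_K:K\bt A\to A\m K$.
\end{proof}

\section{Polar decomposition of the antipode}\label{sec3}

\subsection{Conjugate connections}

\begin{defn}
Let $K$ have a flow, and let $U$ be a connection between $K$ and $Y$. A connection $\widetilde U$ between $\bar K$ and $Y$ is {\em conjugate\/} to $U$ if
\begin{equation}\label{conj}
b_U(\xi,\zeta)^*=b_{\widetilde U}(\xi^\sharp,\zeta^\flat)\qquad\text{for all }\xi,\zeta\in\cT_K .
\end{equation}
\end{defn}

A conjugate is unique if it exists, and the relation is symmetric.

\begin{lem}\label{criterion}
Let $\mathcal S$ be a total set of bounded vectors in $Y$, and let $\tau_t=\Ad\nabla_K^{it}$. The following are equivalent.
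\begin{enumerate}
\item $\widetilde U$ is conjugate to $U$.
\item Equation~\eqref{conj} holds on a total, flow-invariant subset of $\cT_K$.
\item For all $\eta,\eta'\in\mathcal S$, we have $a_U(\eta,\eta')\in\mathcal D(\tau_{-i/2})$ and $\tau_{-i/2}\bigl(a_U(\eta,\eta')\bigr)=\overline{a_{\widetilde U}(\eta',\eta)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $a=a_U(\eta,\eta')$ and $a'=\overline{a_{\widetilde U}(\eta',\eta)}$. Evaluated at $\eta,\eta'$, Equation~\eqref{conj} reads
\begin{equation}\label{conj2}
\m{a\xi,\zeta}=\m{a'\nabla^{1/2}\xi,\nabla^{-1/2}\zeta}.
\end{equation}
This holds on cores of $\nabla^{1/2}$ and $\nabla^{-1/2}$ if and only if $a'\nabla^{1/2}\subseteq\nabla^{1/2}a$, which means $a'=\tau_{-i/2}(a)$.
\end{proof}

\begin{lem}\label{calculus}
For connections which have conjugates, between bimodules with flows:
\begin{enumerate}
\item In the variable $Y$, conjugation commutes with products and multiples. A unitary intertwiner also intertwines the conjugates.
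\item In the variable $K$, the conjugate of a product is the product of the conjugates in the opposite order. If $t$ is a flow-preserving unitary intertwiner, then $\bar t$ intertwines the conjugates.
\item If $U$ preserves the flows, so does $\widetilde U$.
\end{enumerate}
\end{lem}

\begin{proof}
(1). For products use \eqref{products}, Lemma~\ref{criterion}\,(3) and the multiplicativity of $\tau_{-i/2}$. The other claims hold because the $b$-slices of $\widetilde U$ are the adjoints of those of $U$.

(2). For products use \eqref{products}, Lemma~\ref{tomita}\,(2) and Lemma~\ref{criterion}\,(2). The claim on $\bar t$, and also (3), follow by transport of structure from the uniqueness of conjugates.
\end{proof}

\subsection{Manageability and the unitary antipode}

\begin{defn}\label{manageable}
$W$ is {\em manageable\/} if there is a flow $\nabla$ on $H$, for all three actions, such that $W$ preserves the flows and has a unitary conjugate $\widetilde W$.
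\end{defn}

For $N=\mathbb C$ this is Woronowicz's condition, with $\nabla=Q^2$ and with his $\widetilde W$ the adjoint of ours (see \cite[Proposition~1.4]{Wor}). From now on $W$ is manageable. Then $\tau_t=\Ad\nabla^{it}$ leaves $M'$ invariant, hence also $M$. It is the {\em scaling group\/}, and $\Delta\circ\tau_t=\Ad(\nabla^{it}\bt\nabla^{it})\circ\Delta$. The next result is the counterpart of \cite[Theorem~1.5]{Wor} over a general base.

\begin{prop}\label{antipode}
There is an involutive ${}^*$-anti-automorphism $R$ of $M$, commuting with $\tau$, such that $R\circ\alpha=\beta$ and, for bounded $\eta,\eta'\in B$,
\begin{equation}\label{polar}
R\bigl(a(\eta',\eta)\bigr)^*=\tau_{-i/2}\bigl(a(\eta,\eta')\bigr).
\end{equation}
Let $x\in M$ act on the conjugate of an $M$-module as $\overline{R(x)^*}$. Then $W_{\bar A}=\widetilde W$, and $\overline{K\bt K'}=\overline{K'}\bt\bar K$ as $M$-modules. That is, $R$ reverses the comultiplication.
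\end{prop}

\begin{proof}
By (P1) and Lemma~\ref{calculus}\,(1), $\widetilde W$ satisfies the pentagon equation. So by (P2) and Lemma~\ref{calculus}\,(3),
$$
\widetilde W:\bar A\bt A\to A\m{\bar A}
$$
is a flow-preserving unitary intertwiner. We conjugate both sides. By Lemma~\ref{calculus}\,(2), the connection on the left is its own conjugate. By Lemma~\ref{criterion}\,(3), the $a$-slices of $\widetilde W$ are conjugates of elements of $M$. So we can form multiples of $\widetilde W$, and the same criterion shows that the conjugate of the connection on the right is $\widetilde W^{\m A}$. Therefore
$$
A\m{\bar A}\cong\bar A\bt A\cong\bar A\m A ,
$$
compatibly with the connections. Hence $\ell^2\otimes\bar A\cong\ell^2\otimes A$, and $\bar A$ is an $M$-module with $W_{\bar A}=\widetilde W$.

Write the action of $x$ on $\bar A$ as $\overline{R(x)^*}$. Then $R:M\to\cB(H)$ is a normal ${}^*$-anti-homomorphism which exchanges $\alpha$ and $\beta$. It satisfies \eqref{polar} by Lemma~\ref{criterion}. So $R(M)\subseteq M$. It commutes with $\tau$ on the generators, since $\tau_t(a(\eta,\eta'))=a(\nabla^{it}\eta,\nabla^{it}\eta')$. Applying \eqref{polar} twice now gives $R^2=\id$.

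By \eqref{polar} and the formula for $\Delta\circ\tau_t$, the connection of the $M$-module $\overline{A\bt A}$ is conjugate to $W_{A\bt A}$. By Lemma~\ref{calculus}\,(2), it equals the connection of $\bar A\bt\bar A$. This proves the last claim for $K=K'=A$. The general case follows by taking direct sums and summands.
\end{proof}

\begin{rem}
The fundamental unitary of a measured quantum groupoid is manageable. Indeed, by \cite{Les} and \cite[Chapter~3]{En}, it gives back the original Hopf bimodule, it preserves a flow which implements the scaling group, and its slices satisfy \eqref{polar} with $R$ the co-inverse. By Lemma~\ref{criterion}, $W_{\bar A}$ is then conjugate to it.
\end{rem}

By Proposition~\ref{antipode}, the unitaries
$$
V_K=\overline{W_{\bar K}}:\bar B\bt K\to K\bt\bar B
$$
form a corepresentation on $\bar B$. They preserve the flows for $K=A$ and $K=\bar A$. Since $W_{\bar K}:\bar K\bt A\to A\m{\bar K}$ is $M$-linear, so is $V_K$ when it is regarded as a map $\bar A\bt K\to\bar A\m K$. Thus the left action of $\bar A$ is a further action on $\bar B$, by intertwiners of $V_K^*$, and
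\begin{equation}\label{Vlinear}
(1_B\bt V_K)(W_{\bar A}\bt1_K)(1\bt W_K)=W_{\bar A}^{\m K}(V_K\bt1_B).
\end{equation}

\section{Left invariant weights}\label{sec4}

Throughout this section we put
$$
P=\cB(\ell^2)\otimes M,\qquad \cF=\cB(\ell^2)\otimes\beta(N).
$$
We identify $N$ with $1\otimes\alpha(N)$, and write $\Delta_K$ also for $\id\otimes\Delta_K:P\to K[P]$. Note that $\Delta_K(f)=1\bt f$ for $f\in\cF$.

An n.s.f.\ operator-valued weight $G:P\to N$, or the weight $\nu\circ G$, is {\em left invariant\/} if
$$
A[G]\bigl(\Delta(x)\bigr)=G(x)\qquad\text{for all }x\in\gM_G^+ .
$$
The identity then holds for every $M$-module in place of $A$. The definition also makes sense on $fPf$, for a projection $f\in\cF$ with central support $1$. For $f=e_{11}\otimes1$ it is the usual left invariance on $M$, as in \cite{Les}, \cite{En}. Right invariance is its mirror image.

\subsection{A partial trace formula}

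\begin{lem}\label{trace}
Let $U$ be a unitary connection between $K$ and $Y$, with a conjugate $\widetilde U$. For $z\in\cL(K\bt Y)_+$, put $F(z)=Y[E_K](UzU^*)$. Then, for $\xi\in\cT_K$ and $x\in\cL(Y)_+$,
$$
F(L_\xi xL_\xi^*)=L_{\xi^\sharp}^*\widetilde U^*(x\bt1)\widetilde UL_{\xi^\sharp}.
$$
\end{lem}

\begin{proof}
By normality, we may assume that $x=L_\eta L_\eta^*$ with $\eta$ right bounded. Let $\eta'\in Y$ be right bounded as well, and put
$$
\kappa=L_{\eta'}^*U(\xi\otimes\eta)\in K,\qquad \kappa'=L_\eta^*\widetilde U(\xi^\sharp\otimes\eta')\in\bar K .
$$
Equation~\eqref{conj} says that $\m{\kappa,\zeta}=\m{\overline{\kappa'},\nabla^{-1/2}\zeta}$ for all $\zeta\in\cT_K$. Hence $\nabla^{1/2}\kappa=\overline{\kappa'}$. The vector $\kappa$ is right bounded, with $L_\kappa=L_{\eta'}^*UL_\xi L_\eta$. So \eqref{ampl} and \eqref{spatial} give
$$
\m{F(L_\xi xL_\xi^*)\eta',\eta'}=\nu_K(L_\kappa L_\kappa^*)=\|\kappa'\|^2 .
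$$
This is the value of the right side at $\eta'$.
\end{proof}

\subsection{The weight $\Psi$}

Let $Y=\ell^2\otimes B$, so that $P\subseteq\cL(Y)$. Let $U_K=1\otimes W_K$ be its connection with $K$.

\begin{prop}\label{flow}
There is a flow on the bimodule $Y$ such that $U_A$ and $U_{\bar A}$ preserve the flows, and such that the restriction $\Psi$ of $\nu_Y$ to $P$ is semifinite.
\end{prop}

\begin{proof}
Give $\bar B\bt B$ the product connection $(1\bt W_K)(V_K^*\bt1)$. By Lemma~\ref{absorb}, $V_A$ intertwines it with $W_K^{\m{\bar B}}$. By \eqref{Vlinear}, $W_{\bar A}$ intertwines it with $(V_K^*)^{\m B}=1_B\bt V_K^*$. So, for every $K$, we have a unitary intertwiner
$$
\Omega=W_{\bar A}V_A^*:\ B\m{\bar B}\to\bar B\m B=B\bt\bar A .
$$
On the right side, $B$ is only a multiplicity module, and we are free to choose its flow.

Choose a faithful normal {\em state\/} $\omega$ on $\cL(B)$, and let $\nabla_\omega$ be the corresponding flow on the right module $B$. Then $\nabla_\omega\bt\nabla_{\bar A}$ is a flow on the bimodule $\bar B\m B$. For $K=A$ and $K=\bar A$, the connection $1_B\bt V_K^*$ preserves the flows because $V_K$ does. Transport this flow to $Y_0=B\m{\bar B}$ by $\Omega$. By Lemma~\ref{chain},
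$$
\nu_{Y_0}=\omega\circ B[E_{\bar A}]\circ\Ad\Omega .
$$
For $\xi\in\cT_{\bar A}$, let $y_\xi=V_A(L_\xi L_\xi^*\bt1)V_A^*$. By the naturality of $V$, this operator commutes with $M'\bt1$. By Lemma~\ref{trace}, with $U=W_{\bar A}$ and $x=1$,
$$
\nu_{Y_0}(y_\xi)=\omega(L_{\xi^\sharp}^*L_{\xi^\sharp})<\infty .
$$
The supports of the $y_\xi$ have supremum $1$. So $\nu_{Y_0}$ is semifinite on $(M'\bt1)'$.

Finally, an isomorphism of left modules $\ell^2\otimes\bar B\cong\ell^2\otimes L^2(N)$ identifies $\ell^2\otimes Y_0$ with $Y$, compatibly with the connections and with $M'$. We take the flow corresponding to $\Tr\otimes\nu_{Y_0}$.
\end{proof}

Fix this flow. Then $\Psi=\nu\circ G$, where $G$ is the restriction of $E_Y$ to $P$. It is semifinite because $\Psi$ is.

\begin{prop}\label{TK}
For $K=A$ and $K=\bar A$ there is a map $T_K$ from $K[P]_+$ to the extended positive part of $P$, such that $\Delta_K\circ T_K$ is an n.s.f.\ operator-valued weight, $\Psi\circ T_K=\Psi_K$, and
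\begin{equation}\label{TKformula}
T_K(L_\xi xL_\xi^*)=L_{\xi^\sharp}^*\Delta_{\bar K}(x)L_{\xi^\sharp}\qquad(\xi\in\cT_K,\ x\in P_+).
\end{equation}
\end{prop}

\begin{proof}
Let $F$ be as in Lemma~\ref{trace}, for $U=U_K$. Write $\iota=\Delta_K$ and $\psi=\Psi_K$. We have $F\bigl(\iota(b)^*z\iota(b)\bigr)=b^*F(z)b$ for $b\in P$. As $U_K$ preserves the flows, Lemma~\ref{chain} gives $\nu_Y\circ F=\nu_{K\bt Y}=\nu_K\circ K[E_Y]$. So $\psi=\nu_Y\circ F$ on $K[P]_+$.

We do not know that all values of $F$ on $K[P]_+$ are affiliated with $P$, so we argue on a core. Let $\mathcal N$ be the span of the operators $vL_\xi^*\iota(b)$, where $\xi\in\cT_K$, $b\in P$, and $v:Y\to K\bt Y$ intertwines the actions of $P'$. By Lemma~\ref{trace} and polarization, $F(z'^*z)$ is defined and lies in $P$ for all $z,z'\in\mathcal N$. Hence
\begin{equation}\label{onN}
\psi(z^*z)=\Psi\bigl(F(z^*z)\bigr)\qquad(z\in\mathcal N).
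\end{equation}
Let $\mathcal I\subseteq\mathcal N$ be the span of the $vxL_\xi^*$ with $x\in\gN_G$. It is a $\sigma$-weakly dense left ideal of $K[P]$. It lies in $\gN_\psi$ by \eqref{ampl} and \eqref{spatial}, and it is $\sigma^\psi$-invariant by Lemma~\ref{chain}. By Lemma~\ref{core} in the Appendix, it is a core for $\Lambda_\psi$.

Let $b=\sigma^\Psi_{-i}(a)$. By \eqref{onN} and (H2), right multiplication by $\iota(b)$, or by $\iota(a)^*$, is bounded on $\mathcal I$ for the norm $\|\Lambda_\psi(\,\cdot\,)\|$. Moreover, for $z,z'\in\mathcal I$,
$$
\psi\bigl(\iota(a)z'^*z\bigr)=\Psi\bigl(aF(z'^*z)\bigr)=\Psi\bigl(F(z'^*z)b\bigr)=\psi\bigl(z'^*z\,\iota(b)\bigr).
$$
These statements extend from the core to $\gN_\psi$. So (H2) gives $\iota(b)=\sigma^\psi_{-i}(\iota(a))$, and then $\sigma^\psi_t\circ\iota=\iota\circ\sigma^\Psi_t$. Now (H1) gives $T_K$.

For $z=L_\xi xL_\xi^*$ and every $b\in\gN_\Psi$, we have
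$$
\Psi\bigl(b^*T_K(z)b\bigr)=\psi\bigl(\iota(b)^*z\iota(b)\bigr)=\Psi\bigl(b^*F(z)b\bigr).
$$
Hence $T_K(z)=F(z)$, which is \eqref{TKformula}.
\end{proof}

Call a weight $\Psi'=\nu\circ G'$ on $P$ {\em strongly invariant\/} if $\Psi'\circ T_K=\Psi'_K$ for $K=A$ and $K=\bar A$. Here $G':P\to N$ is an n.s.f.\ operator-valued weight. Thus $\Psi$ is strongly invariant.

\begin{prop}\label{leftinv}
Let $\nu\circ G'$ be strongly invariant, and let $x\in P_+$. If one of $G'(x)$ and $A[G'](\Delta(x))$ is bounded, then they are equal. In particular, $G'$ is left invariant.
\end{prop}

\begin{proof}
Let $\zeta\in\cT_A$ and $\xi=\zeta^\sharp$. By \eqref{ampl}, \eqref{TKformula} and Lemma~\ref{tomita}\,(3),
\begin{align*}
\m{A[G'](\Delta(x))\zeta,\zeta}&=\Psi'\bigl(L_\zeta^*\Delta(x)L_\zeta\bigr)=\Psi'_{\bar A}(L_\xi xL_\xi^*)\\
&=\nu_{\bar A}\bigl(L_\xi G'(x)L_\xi^*\bigr)=\m{G'(x)\zeta,\zeta}.\qedhere
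\end{align*}
\end{proof}

\subsection{The modular group of a left invariant weight}

To classify the invariant weights, we need the modular group of an arbitrary one. The last step of the following proof adapts an argument of Kustermans and Vaes \cite{KV}.

\begin{prop}\label{modular}
If $\Psi'=\nu\circ G'$ is left invariant, then $\Delta\circ\sigma^{\Psi'}_t=\sigma^{\Psi'_A}_t\circ\Delta$.
\end{prop}

\begin{proof}
Let $Z$ be the GNS space of $\Psi'$, with GNS map $\Lambda'$, Tomita operator $S$ and modular operator $\nabla'=S^*S$. It is a bimodule over $N\subseteq P$, with flow $\nabla'$. For $x,y\in\gN:=\gN_{G'}\cap\gN_{\Psi'}$, the vector $\Lambda'(x)$ is right bounded and $L_{\Lambda'(y)}^*L_{\Lambda'(x)}=G'(y^*x)$. So left invariance says that there are isometries $X_K:Z\bt K\to K\bt Z$ with
\begin{equation}\label{XK}
L_\xi^*X_K\bigl(\Lambda'(x)\otimes\zeta\bigr)=\Lambda'\bigl(L_\xi^*\Delta_K(x)L_\zeta\bigr)
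\end{equation}
for right bounded $\xi,\zeta\in K$. It also shows that $L_\xi^*\Delta_K(x)L_\zeta\in\gN$. By \eqref{XK}, the $X_K$ are natural in $K$ and are bimodule maps (for the right action, use $L_\zeta n=L_{\zeta\sigma_{i/2}(n)}$ with $n$ entire). By coassociativity, they form a corepresentation.

We claim that $X_{\bar A}^*$ is conjugate to $X_A^*$. Lemma~\ref{absorb} gives
$$
(1_Z\bt W_K)(X_K^*\bt1_B)=(X_A^*\bt1_K)\,W_K^{\m Z}\,(1_K\bt X_A).
$$
So the $b$-slices of the product connection on the left are the compressions by $X_A$ of those of $W_K^{\m Z}$. Hence these product connections, for $K=A$ and $K=\bar A$, are conjugate. Let $a=a_{X_A^*}(\eta,\eta')$ and $a'=\overline{a_{X_{\bar A}^*}(\eta',\eta)}$, with $\eta,\eta'\in\cT_Z$. Let $w$ be an $a$-slice of $W$ at vectors of $\cT_B$. By \eqref{products} and Lemma~\ref{criterion}, we have $\tau_{-i/2}(wa)=\tau_{-i/2}(w)a'$. That is,
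$$
\m{a\xi,w^*\zeta}=\m{a'\nabla^{1/2}\xi,\nabla^{-1/2}w^*\zeta}\qquad(\xi,\zeta\in\cT_A).
$$
The vectors $w^*\zeta$ are total, by the unitarity of $W$ and Lemma~\ref{tomita}\,(1). They form a flow-invariant set, so they span a core for $\nabla^{-1/2}$. Thus \eqref{conj2} holds, and the claim follows.

For $\xi,\zeta\in\cT_K$, put $c_K(\xi,\zeta)=L_\xi^*X_KR_\zeta$, and write $c=c_A$. The claim says that $c(\xi,\zeta)^*=c_{\bar A}(\xi^\sharp,\zeta^\flat)$. As $\Lambda'(\gN\cap\gN^*)$ is a core for $S$, Equation~\eqref{XK} gives
$$
c_K(\xi,\zeta)S\subseteq Sc_K(\zeta,\xi).
$$
Taking adjoints for $K=\bar A$, we get $c(\nabla^{-1}\zeta,\nabla\xi)S^*\subseteq S^*c(\xi,\zeta)$. Together with the inclusion for $K=A$, this gives
$$
c(\nabla^{-1}\zeta,\nabla\xi)\nabla'\subseteq\nabla'c(\zeta,\xi).
$$
Let $\rho_t=\Ad\nabla'^{it}$ and $c_z=c(\nabla^{i\bar z}\zeta,\nabla^{iz}\xi)$. The function $z\mapsto c_z$ is entire and bounded on horizontal strips, and we have just shown that $\rho_{-i}(c_z)=c_{z-i}$. So $z\mapsto\rho_{-z}(c_z)$ is entire and has period $i$. It is bounded by the three lines theorem, hence constant. By \eqref{XK}, this means
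$$
\sigma^{\Psi'}_t\bigl(L_\zeta^*\Delta(x)L_\xi\bigr)=L_{\nabla^{it}\zeta}^*\,\Delta\bigl(\sigma_t^{\Psi'}(x)\bigr)L_{\nabla^{it}\xi},
$$
first for $x\in\gN$ and then for all $x\in P$. By Lemma~\ref{chain}, this is the assertion.
\end{proof}

\begin{prop}\label{fixed}
We have $\cF=\{x\in P\cap N':\Delta(x)=1\bt x\}$. The modular group of every left invariant weight leaves $\cF$ invariant.
\end{prop}

\begin{proof}
Suppose first that $x\in M\cap\beta(N)'$ satisfies $\Delta(x)=x\bt1$. For $y\in\gM_G^+$,
$$
A[G]\bigl(\Delta((1\otimes x)y(1\otimes x)^*)\bigr)=xG(y)x^* .
$$
This is bounded, so it lies in $\alpha(N)$ by Proposition~\ref{leftinv}. Replacing $x$ by $1+i^kx$ and polarizing, we get $xG(y)\in\alpha(N)$. The elements $G(y)$ span a dense ideal of $\alpha(N)$, so $x\in\alpha(N)$.

Applying $R$, we see that $x\in M\cap\alpha(N)'$ and $\Delta(x)=1\bt x$ imply $x\in\beta(N)$. The first statement follows by taking matrix entries. For the second, use Proposition~\ref{modular} and note that $\sigma_t^{\Psi'_A}(1\bt f)=1\bt\sigma_t^{\Psi'}(f)$ by Lemma~\ref{chain}.
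\end{proof}

\subsection{The one-parameter group $\gamma$}

Let $\gamma_t$ be the restriction of $\sigma^\Psi_t$ to $\cF$. A {\em perturbation\/} of $\gamma$ is a group $\Ad u_t\circ\gamma_t$, where $u$ is a continuous unitary $\gamma$-cocycle in $\cF$.

\begin{prop}\label{classification}
An n.s.f.\ weight $\Psi'$ on $P$ is left invariant if and only if $u_t=[D\Psi':D\Psi]_t$ lies in $\cF$ for all $t$. It is then strongly invariant.
\end{prop}

\begin{proof}
If $\Psi'$ is left invariant, so is the balanced weight $\Psi\oplus\Psi'$ on $M_2\otimes P$, which is another copy of $P$. By Proposition~\ref{fixed}, its modular group leaves $M_2\otimes\cF$ invariant. So $u_t\in\cF$.

Conversely, let $u_t\in\cF$. As $\cF$ commutes with $N$, (H1) shows that $\Psi'$ has the form $\nu\circ G'$. By Lemma~\ref{chain} and (H1),
$$
[D\Psi'_K:D\Psi_K]_t=1\bt u_t=\Delta_K(u_t)=[D(\Psi'\circ T_K):D(\Psi\circ T_K)]_t .
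$$
So $\Psi'$ is strongly invariant, and hence left invariant.
\end{proof}

\begin{prop}\label{corner}
Let $f\in M_n\otimes\beta(N)\subseteq\cF$ be a projection with central support $1$ in $\cF$. Then $fPf$ has a left invariant n.s.f.\ operator-valued weight if and only if a perturbation of $\gamma$ fixes $f$. Every such weight is the restriction of a strongly invariant one on $P$ whose modular group fixes $f$.
\end{prop}

\begin{proof}
A perturbation fixing $f$ gives, by Proposition~\ref{classification}, a left invariant weight with $f$ in its centralizer. Its restriction to $fPf$ is n.s.f.\ and left invariant.

Conversely, let $T$ be left invariant on $fPf$. Choose partial isometries $v_1=f,v_2,\dots$ in $\cF$ with $v_i^*v_i=f$ and $\sum v_iv_i^*=1$. Then $x\mapsto\sum_iT(v_i^*xv_i)$ is n.s.f.\ and left invariant on $P$, and its modular group fixes $f$. Now apply Proposition~\ref{classification}.
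\end{proof}

\section{The measured quantum groupoid}\label{sec5}

We use the definition of \cite{En}. A {\em measured quantum groupoid\/} is a Hopf bimodule with a left invariant n.s.f.\ operator-valued weight $T_L:M\to\alpha(N)$, a right invariant one $T_R:M\to\beta(N)$, and an n.s.f.\ weight $\mu$ on $N$, such that the modular groups of $\mu\circ\alpha^{-1}\circ T_L$ and $\mu\circ\beta^{-1}\circ T_R$ commute.

\subsection{Quasi-invariance}

Suppose that $M$ has a left invariant $T_L$. By Proposition~\ref{antipode}, $T_R=R\circ T_L\circ R$ is right invariant. By Propositions~\ref{corner} and \ref{fixed}, the modular group of $T_L$ on $\alpha(N)'\cap M$ induces a one-parameter group $\gamma^0$ on $N$, through $\beta$. The following proof follows the pattern of the algebraic argument in \cite[\S5.3]{K}.

\begin{prop}\label{quasi}
If $\gamma^0$ preserves an n.s.f.\ weight $\mu$, then $(N,M,\alpha,\beta,\Delta,T_L,T_R,\mu)$ is a measured quantum groupoid.
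\end{prop}

\begin{proof}
Let $\sigma^L$ be the modular group of $\Phi=\mu\circ\alpha^{-1}\circ T_L$. The other modular group is $\sigma^R_t=R\sigma^L_{-t}R$. Put $u_t=[D\mu:D\nu]_t$ and $\tau'_t=\Ad\bigl(\alpha(u_t)\beta(u_t^*)\bigr)\circ\tau_t$. This is a one-parameter group which commutes with $R$ and induces $\sigma^\mu$ on $\alpha(N)$ and on $\beta(N)$. With $*$ denoting the fibre product of automorphisms,
\begin{equation}\label{three}
\Delta\tau'_t=(\tau'_t*\tau'_t)\Delta,\qquad\Delta\sigma^L_t=(\tau'_t*\sigma^L_t)\Delta,\qquad\Delta\sigma^R_t=(\sigma^R_t*\tau'_{-t})\Delta .
\end{equation}
Indeed, the first two hold with $\nu$ in place of $\mu$, the second by Proposition~\ref{modular}. They persist because $\Ad\beta(u_t^*)*\Ad\alpha(u_t)=\id$. The third follows by applying $R$.

Let $\kappa=\sigma^R_t\tau'_t$. It fixes $\beta(N)$ pointwise, and $\Delta\kappa=(\kappa*\id)\Delta$. On $\alpha(N)$ it induces $\gamma^0_{-t}\sigma^\mu_t$, which preserves $\mu$. On $K=\ell^2\otimes A$ it is implemented by a unitary $w$, which lies in $\cL(K)$. So for $x\in\gM_{T_L}^+$,
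$$
K[T_L]\bigl(\Delta_K(\kappa(x))\bigr)=w\,K[T_L]\bigl(\Delta_K(x)\bigr)w^*=\kappa\bigl(T_L(x)\bigr).
$$
By Proposition~\ref{leftinv}, $T_L(\kappa(x))=\kappa(T_L(x))$, so $\Phi(\kappa(x))=\Phi(x)$. If only $\Phi(x)<\infty$, apply this to $p_nxp_n$, with $p_n$ the spectral projection of $T_L(x)$ for $[0,n]$. Lower semicontinuity gives $\Phi(\kappa(x))\le\Phi(x)$. The same holds for $\kappa^{-1}$. Hence $\Phi\circ\kappa=\Phi$, and $\kappa$ commutes with $\sigma^L_s$.

Let $\theta$ be the commutator of $\kappa$ and $\tau'_s$. The first equation of \eqref{three} gives $\Delta\theta=(\theta*\id)\Delta$. The second gives $\Delta=(\theta*\id)\Delta$, because $\kappa$ commutes with $\sigma^L_s$. So $\theta=\id$. Therefore $\sigma^R$ commutes with $\tau'$, and by applying $R$, so does $\sigma^L$. It follows that $\sigma^L_s$ commutes with $\sigma^R_t=\kappa\tau'_{-t}$.
\end{proof}

\subsection{Change of base}\label{base}

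Let $N^s=\cB(\ell^2)\otimes N$, with the weight $\Tr\otimes\nu$. Let $H^s=\ell^2\otimes\overline{\ell^2}\otimes\overline{\ell^2}\otimes H$, where the three new factors carry the $\cB(\ell^2)$-parts of $\alpha$, $\beta$ and $\hat\beta$. Over $(\cB(\ell^2),\Tr)$ we have $\overline{\ell^2}\bt\ell^2=\mathbb C$. So $A^s\bt B^s$ and $B^s\bt A^s$ are the old spaces, tensored with one factor for each of the four remaining actions.

Hence $W^s=1\otimes W$ is a pseudo-multiplicative unitary over $N^s$, the {\em stabilization\/} of $W$. Its algebra is $M^s=\cB(\ell^2)\otimes\cB(\overline{\ell^2})\otimes M$. It is manageable, with flow $1\otimes\nabla$ and conjugate $1\otimes\widetilde W$. Indeed, on tensors with basis vectors, both sides of \eqref{conj} are tensored with the same operator, and Lemma~\ref{criterion}\,(2) applies.

More generally, let $p\in N^s$ be a projection with central support $1$, fixed by $\id\otimes\sigma_t$. Then $Xp\bt pY=X\bt Y$ for modules over $N^s$, the first product being taken over $pN^sp$. So $W^s$ restricts to a manageable pseudo-multiplicative unitary $W^p$ over $pN^sp$, on the space $\alpha(p)\beta(p)\hat\beta(p)H^s$. Its algebra $M^p$ is the corner of $M^s$ by $\alpha(p)\beta(p)$, with the restricted comultiplication.

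\subsection{An example without invariant weights}\label{example}

Let $\mathsf G$ be the $ax+b$ group. Let $L(\mathsf G)$ be its group von Neumann algebra, with comultiplication $\Delta_{\mathsf G}$ and Plancherel weight $\varphi$. The dilations give a one-parameter group of unitaries $\lambda_s\in L(\mathsf G)$ with
$$
\Delta_{\mathsf G}(\lambda_s)=\lambda_s\otimes\lambda_s,\qquad\sigma^\varphi_t(\lambda_s)=e^{ist}\lambda_s .
$$
Let $\ell_s$ be the translations of $L^2(\mathbb R,dq)$. Let $N\cong L^\infty(\mathbb R)$ be the algebra they generate, with its Plancherel trace $\nu$. Put
$$
M=L(\mathsf G)\otimes\cB(L^2(\mathbb R)),\qquad\alpha(\ell_s)=\lambda_s\otimes\ell_s,\qquad\beta(\ell_s)=1\otimes\ell_s .
$$
The $M$-module $K=L^2(\mathsf G)\otimes L^2(\mathbb R)$ is $L^2(\mathsf G)\otimes L^2(N)$ as a right module. Thus $M*M=L(\mathsf G)\otimes M$, and $\Delta=\Delta_{\mathsf G}\otimes\id$ makes $M$ a Hopf bimodule.

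Let $E(k)=\int\ell_sk\ell_s^*\,ds$, the trace-preserving operator-valued weight from $\cB(L^2(\mathbb R))$ to $N$. Let $v\in M$ be multiplication by $q\mapsto\lambda_q$, so that $\alpha=\Ad v\circ\beta$. Define
$$
T_R=\varphi\otimes E,\qquad T_L=\Ad v\circ T_R\circ\Ad v^* .
$$
For $x\in M_+$, put $y=v^*xv$ and $k=(\varphi\otimes\id)(y)$. We use $\Delta(v)=v_{13}v_{23}$, the invariance of $\varphi$ in the form of \cite[Proposition~3.1]{KV2}, and $\Ad(1\otimes\ell_s)(v)=(\lambda_{-s}\otimes1)v$. They give
\begin{align*}
K[T_L]\bigl(\Delta(x)\bigr)&=(\id\otimes\varphi\otimes E)\bigl(v_{13}\Delta(y)v_{13}^*\bigr)\\
&=(\id\otimes E)\bigl(v(1\otimes k)v^*\bigr)=v\bigl(1\otimes E(k)\bigr)v^*=T_L(x).
\end{align*}
So $T_L$ is left invariant. The unitary $v$ identifies $L^2(\mathsf G)\otimes L^2(N)$ with $K$ as a left module. So the mirror amplification of $T_R$ is $\Ad v\circ(\varphi\otimes\id\otimes E)\circ\Ad v_{23}^*$, and the same computation shows that $T_R$ is right invariant. The two modular groups are $\sigma^\varphi_t\otimes\Ad e^{-itq}$ and $\sigma^\varphi_t\otimes\id$, which commute.

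We have obtained a measured quantum groupoid. Its fundamental unitary $W$ is manageable, by the remark after Proposition~\ref{antipode}. Here $\gamma^0_t(\ell_s)=e^{-ist}\ell_s$. So, by Proposition~\ref{classification}, $\gamma$ and all its perturbations act on the centre $L^\infty(\mathbb R)$ of $\cF$ by translations.

Let $p\in M_2\otimes L^\infty(\mathbb R)$ be equal to $e_{11}$ on $\mathbb R_-$ and to $1$ on $\mathbb R_+$, and consider $W^p$. Suppose that $M^p$ has a left invariant n.s.f.\ operator-valued weight. Cut it down by $\alpha(e_{11}\otimes1)$, which lies in its range algebra. We get a left invariant one on $fPf$, where $f\in\cF$ is a projection of rank $1$ over $\mathbb R_-$ and of rank $2$ over $\mathbb R_+$. By Proposition~\ref{corner}, a perturbation of $\gamma$ fixes $f$. Then the rank function of $f$ is translation invariant, which is false. So $M^p$ has no left invariant n.s.f.\ operator-valued weight. By Proposition~\ref{antipode}, it has no right invariant one either.

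\subsection{The main theorem}

We call $N$ {\em atomic\/} if it is a direct sum of type~I factors.

\begin{thm}\label{main}
Let $W$ be a manageable pseudo-multiplicative unitary over $N$, acting on a separable Hilbert space, and let $(N,M,\alpha,\beta,\Delta)$ be its Hopf bimodule.
\begin{enumerate}
\item The algebra $\cB(\ell^2)\otimes M$ has a left invariant n.s.f.\ operator-valued weight. Its modular group restricts to a one-parameter group $\gamma$ on $\cB(\ell^2)\otimes\beta(N)$, which is independent of the weight up to perturbation.
\item $M$ has left and right invariant n.s.f.\ operator-valued weights if and only if a perturbation of $\gamma$ fixes $e_{11}\otimes1$. This is the case if $N$ is abelian, atomic or properly infinite.
\item If $N$ is atomic or properly infinite, the Hopf bimodule underlies a measured quantum groupoid. In particular this holds for the stabilization $W^s$, whatever $N$ is.
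\item There is a manageable pseudo-multiplicative unitary over $L^\infty(\mathbb R_-)\oplus\bigl(M_2\otimes L^\infty(\mathbb R_+)\bigr)$ whose Hopf bimodule has no left invariant and no right invariant n.s.f.\ operator-valued weight.
\end{enumerate}
\end{thm}

\begin{proof}
(1) follows from Propositions~\ref{flow}, \ref{TK}, \ref{leftinv}, \ref{fixed} and \ref{classification}. The criterion in (2) is Proposition~\ref{corner}, together with $T_R=R\circ T_L\circ R$. The three cases satisfy it by Lemma~\ref{perturb} in the Appendix. If $N$ is atomic or properly infinite, that lemma also lets us choose $T_L$ so that $\gamma^0$ preserves an n.s.f.\ weight. Then Proposition~\ref{quasi} gives (3), and $N^s$ is always properly infinite. Finally, (4) was shown in \S\ref{example}.
\end{proof}

\section{Appendix: Two results on von Neumann algebras}\label{appx}

Both results rest on standard techniques. We give the proofs in the form needed above.

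\subsection{Cores}

\begin{lem}\label{core}
Let $\psi$ be an n.s.f.\ weight. Let $\mathcal I\subseteq\gN_\psi$ be a $\sigma$-weakly dense, $\sigma^\psi$-invariant left ideal. Then $\mathcal I$ is a core for $\Lambda_\psi$, with respect to the $\sigma$-weak topology on the algebra and the norm on the Hilbert space.
\end{lem}

\begin{proof}
The domain $\bar{\mathcal I}$ of the closure of $\Lambda_\psi|_{\mathcal I}$ is a left ideal. Choose a bounded sequence of self-adjoint elements $e_n\in\mathcal I$ converging strongly to $1$. Put $f_n=\pi^{-1/2}\int e^{-t^2}\sigma^\psi_t(e_n)\,dt$. These elements lie in $\bar{\mathcal I}$ and are entire, and both $f_n$ and $\sigma^\psi_{-i/2}(f_n)$ converge strongly to $1$. For $z\in\gN_\psi$ we have $zf_n\in\bar{\mathcal I}$, $zf_n\to z$, and
$$
\Lambda_\psi(zf_n)=J_\psi\sigma^\psi_{-i/2}(f_n)J_\psi\Lambda_\psi(z)\to\Lambda_\psi(z).
$$
So $z\in\bar{\mathcal I}$.
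\end{proof}

\subsection{Perturbation of one-parameter groups}

\begin{lem}\label{perturb}
Let $\gamma$ be a continuous one-parameter automorphism group of $\cB(\ell^2)\otimes N_0$, where $N_0$ is abelian, atomic or properly infinite. Then $\gamma$ has a perturbation of the form $\id\otimes\gamma^0$. In the last two cases, $\gamma^0$ can be chosen to preserve an n.s.f.\ weight.
\end{lem}

\begin{proof}
We use Kallman's theorem \cite{Kal}: a continuous one-parameter group of inner automorphisms of a von Neumann algebra with separable predual is implemented by a one-parameter unitary group in the algebra. It applies whenever the algebra has type~I and the group fixes the centre.

{\em Atomic case.} By continuity, $\gamma$ fixes the minimal central projections. So it has a trivial perturbation.

{\em Properly infinite case.} Choose isometries $s_i\in\cB(\ell^2)\otimes N_0$ with $s_is_j^*=e_{ij}\otimes1$. Then $u_t=\sum_is_i\gamma_t(s_i^*)$ is a cocycle, and the perturbed group fixes every $s_is_j^*$. So it has the form $\id\otimes\gamma^0$. Repeating this in $N_0\cong\cB(L^2(\mathbb R))\otimes N_0$, we may assume that $\gamma^0=\id\otimes\gamma^1$. Now perturb it to $\Ad\ell_t\otimes\gamma^1_t$. Integration over this group is an n.s.f.\ operator-valued weight onto its fixed point algebra, since it is bounded on $1_{[-n,n]}\otimes1$. Composing it with a faithful normal state gives an invariant n.s.f.\ weight.

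{\em Abelian case.} Let $\gamma^0$ be the restriction of $\gamma$ to the centre $N_0=L^\infty(X)$. Realize it by a nonsingular Borel action of $\mathbb R$ on a standard space $X$. Over the set of fixed points, Kallman's theorem applies. So we may assume that there are no fixed points.

The automorphisms $\gamma_t\circ(\id\otimes\gamma^0_{-t})$ are inner. They define a Borel cocycle $c:\mathbb R\times X\to PU(\ell^2)$, which we may take to satisfy the cocycle identity everywhere (for this and for the point realization, see \cite[Appendix~B]{Zi}). It is enough to lift $c$ to a Borel cocycle with values in $U(\ell^2)$.

A Borel action of $\mathbb R$ without fixed points is isomorphic to a flow built under a function, over a Borel automorphism $\theta$ of some space $X_0$ \cite{Wa}. Write $x=s(x)\cdot x_0$, with $s(x)$ the height of $x$ above $x_0\in X_0$. Define the integer $n(t,x)$ as the signed number of returns to $X_0$ up to time $t$, so that $(t\cdot x)_0=\theta^{n(t,x)}x_0$. Then
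$$
c(t,x)=b(t\cdot x)\,c_0\bigl(n(t,x),x_0\bigr)\,b(x)^{-1},
$$
where $b(x)=c(s(x),x_0)$ and $c_0$ is the induced cocycle for the action of $\mathbb Z$ on $X_0$. Lift $b$ and $c_0(1,\,\cdot\,)$ by a Borel section of $U(\ell^2)\to PU(\ell^2)$. The second lift generates a cocycle for $\mathbb Z$, and the displayed formula then defines the required lift of $c$.
\end{proof}

\end{document}
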